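\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{{\sc Proof. }}{\hfill$\Box$\vspace{0.1in}}
\newcommand{\val}{\mathit{val}}
\newcommand{\opt}{\mathit{opt}}
\title{A $(\frac{9}{10}-\epsilon)$-Approximation Algorithm for\\ Maximum Internal Spanning Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the {\em maximum internal spanning tree problem} (MIST for short), we seek a spanning tree of a given graph with as many non-leaves as possible. The best ratio known for MIST has been $\frac{13}{17}$ since 2016. For every fixed $\epsilon>0$, we give a deterministic polynomial-time local search algorithm that achieves a ratio of $\frac{9}{10}-\epsilon$. The constant $\frac{9}{10}$ is tight for the algorithm, and there are local optima this bad for exchanges of any fixed size. As consequences, we obtain ratios of $\frac{9}{10}-\epsilon$ for maximum path cover and $\frac{11}{10}+\epsilon$ for the traveling salesman problem with distances one and two. The previous best ratios for these problems were $\frac67$ and $\frac87$.
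\end{abstract}

\section{Introduction}\label{sec:intro}
The input of the {\em maximum internal spanning tree problem} (MIST for short) is a connected graph $G$, and the goal is a spanning tree of $G$ with the largest number of internal vertices. The problem generalizes the Hamiltonian path problem and is APX-hard \cite{LZ14}.

The first approximation algorithms for MIST were based on local search. Prieto and Sloper \cite{PS03} obtained a ratio of $\frac12$, Knauer and Spoerhase \cite{KS09} obtained $\frac35$, and Li {\em et al.}~\cite{LCW14} obtained $\frac23$. Li and Zhu \cite{LZ14} reached $\frac34$ by starting instead from a maximum triangle-free path-cycle cover. Chen, Harada, and Wang \cite{CHW16} refined that approach to reach $\frac{13}{17}$, which to our knowledge is still the record. For the vertex-weighted version, Zhang and Zhang \cite{ZZ26} recently obtained $\frac7{10}$.

MIST is at least as hard to approximate as the {\em maximum path cover problem}, which asks for vertex-disjoint paths with the largest total number of edges. The best known ratio for that problem is $\frac67$, and the best known ratio for the closely related {\em $(1,2)$-TSP} is $\frac87$. Both are due to Berman and Karpinski \cite{BK06}; see also \cite{AMP18}. Zhong \cite{Zho19} showed that their local search cannot do better than $\frac{11}{10}$ for the $(1,2)$-TSP with exchanges of any fixed size.

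In this paper, we achieve a ratio of $\frac9{10}-\epsilon$ for MIST, and thereby also improve both ratios of \cite{BK06}. The running time is polynomial for fixed $\epsilon$, but its exponent is enormous.

The analysis has three ingredients. First, we imagine moving a local optimum towards an optimal tree in a constant number of rounds, each consisting of many small changes that do not decrease its value. Every change depends on boundedly many earlier ones, so none of them can be an improvement. Noguchi and Terao \cite{NT26} use this kind of argument in their approximation scheme for 2-matchings without triangles and squares, and it is related to the local simulation of Nguyen and Onak \cite{NO08}. Second, a discharging argument shows that the movement can continue as long as the ratio is below $\frac9{10}-\epsilon$. Third, we must deal with connectivity, which, unlike the absence of short cycles, is not a local condition. For this purpose, the algorithm has a secondary objective that discourages long paths in the tree.

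Section~\ref{sec:def} fixes the notation and Section~\ref{sec:algo} presents the algorithm. Section~\ref{sec:ops} describes the changes used in the analysis, Section~\ref{sec:count} shows that many of them are available, and Section~\ref{sec:rounds} shows how to perform them. Section~\ref{sec:analysis} proves the main theorem, its consequences, and its tightness.

\section{Basic Definitions}\label{sec:def}
All graphs are simple and undirected. Throughout, $G$ is the connected input graph, $V$ is its vertex set, and $n=|V|$. We write $d_H(v)$ for the degree of $v$ in a graph $H$. A vertex of degree~1 is a {\em leaf}, and one of degree at least~3 is a {\em branch vertex}. We use $\opt$ (or $\opt(G)$) for the maximum number of non-leaves in a spanning tree of $G$.

For a connected graph $H$, let $\mu(H)=|E(H)|-|V(H)|+1$. The {\em value} of a connected spanning subgraph $H$ of $G$ is
\[ \val(H)=(\mbox{the number of non-leaves of }H)-\mu(H). \]

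\begin{lemma}\label{lem:tree}
Given $H$, we can find in polynomial time a spanning tree with at least $\min\{\val(H),\opt\}$ internal vertices.
\end{lemma}
\begin{proof}
If $H$ is neither a tree nor a cycle, then some cycle of $H$ contains a branch vertex. Deleting an edge of the cycle at this vertex creates at most one leaf, and so does not decrease the value. Repeating this, we reach a tree or a Hamiltonian cycle. The latter contains an optimal tree.
\end{proof}

We need the following reduction of Fomin {\em et al.}; it consists of Rules~2 and~3 in \cite{FGST13} and the proof that Rule~3 is sound.

\begin{lemma}\label{lem:kernel}{\rm \cite{FGST13}}
In polynomial time, we can find either a spanning tree of $G$ with at least $n/3-1$ internal vertices, or a connected graph $G'$ with fewer vertices and an integer $c\ge0$ such that $\opt(G)=\opt(G')+c$. In the latter case, any spanning tree of $G'$ can be turned in polynomial time into one of $G$ with at least $c$ more internal vertices.
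\end{lemma}

This reduction preserves approximation ratios, and graphs of constant size can be solved exactly. So, we assume that $\opt\ge n/4$ and that $n$ exceeds any constant depending only on $\epsilon$ that we need.

A {\em pair} $(H,T)$ consists of a connected spanning subgraph $H$ of $G$ and a spanning tree $T$ of $H$. Its value is $\val(H)$; the tree $T$ only certifies connectivity. The {\em distance} between pairs $(H,T)$ and $(H',T')$ is $|E(H)\triangle E(H')|+|E(T)\triangle E(T')|$.

For the analysis, we fix an optimal spanning tree $O$, and let $I$ be its set of internal vertices. An edge of $H$ not in $O$ is {\em foreign}, while an edge of $O$ not in $H$ is {\em missing}. We call $H$ (and a pair containing it) {\em normal} if no leaf of $H$ is incident to a missing edge. In that case, each leaf of $H$ is a leaf of $O$ and has the same edge in both graphs.

\section{The Algorithm}\label{sec:algo}
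The algorithm uses a small rational $\delta>0$, the number $\gamma=\delta^2/2$, and two integer functions $M(a)>a$ and $k(a)$. They depend only on $\epsilon$ and will be chosen in Sections~\ref{sec:rounds} and~\ref{sec:analysis}.

Fix a vertex $r$. The algorithm maintains an integer $a$, and we write $M=M(a)$ and $k=k(a)$. A {\em skeleton} of $T$ is a set $S\ni r$ such that $T[S]$ is connected and every vertex is within distance $M$ of $S$ in $T$. A vertex is {\em remote} if its distance from $S$ in $T$ exceeds $a$. Given positive vertex weights $\lambda$ with sum $n$, the {\em cost} of $(H,T,S)$ is
\[ |S|+\gamma\sum_{v\ \rm remote}\bigl(\lambda(v)+d_H(v)\bigr). \]

\begin{enumerate}
\item Let $H=T$ be an arbitrary spanning tree of $G$.
\item\label{step:reset} Set $S=V$ and $a=0$.
\item\label{step:stage} Store $(H,T,S)$ and set $\lambda(v)=1$ for all $v$. Perform the following {\em run} $N=\lceil(\log_2n)/\delta\rceil$ times.
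 \begin{enumerate}
 \item Restore the stored triple.
 \item\label{step:side} While changing at most $k$ elements of $E(H)$, $E(T)$, and $S$ in total gives a pair and a skeleton with the same value and with cost smaller by at least~1, make such a change.
 \item\label{step:up} If changing at most $k$ edges of $H$ gives a connected spanning subgraph of larger value, then replace $H$ by it, let $T$ be any spanning tree of $H$, and go to Step~\ref{step:reset}.
 \item\label{step:next} If $\sum_{v\ \rm remote}(\lambda(v)+d_H(v))>\delta n$, then set $a=M$ and start Step~\ref{step:stage} anew with the current triple.
 \item Double $\lambda(v)$ for each remote $v$, and rescale $\lambda$ to have sum $n$.
 \end{enumerate}
\item Apply Lemma~\ref{lem:tree} to $H$ and return the tree.
\end{enumerate}

\begin{lemma}\label{lem:time}
For fixed $\epsilon$, the algorithm runs in polynomial time.
\end{lemma}
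\begin{proof}
The value increases at most $n$ times. It is always nonnegative, so $|E(H)|<2n$. A stored triple has no remote vertex, so its cost is $|S|\le n$. Hence a run makes at most $n$ changes, and a jump in Step~\ref{step:next} shrinks the stored skeleton by at least $\gamma\delta n$. Thus at most $1/(\gamma\delta)$ such jumps occur between two executions of Step~\ref{step:reset}. Consequently $a$, $M$, and $k$ are bounded in terms of $\epsilon$, and all searches can be done exhaustively.
\end{proof}

The repeated runs are an instance of the multiplicative weights method \cite{AHK12}. They ensure that in some run, few edges of the unknown tree $O$ meet remote vertices. The next lemma contains all that we need to know about the algorithm. In it, $a$, $M$, and $k$ have their final values.

\begin{lemma}\label{lem:stable}
There are a normal pair $(H_0,T_0)$ whose value is the final value of $H$, a skeleton $S$ of $T_0$, and vertex weights $\omega$ such that the following hold for $G_0=H_0\cup O$.
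\begin{enumerate}
\item\label{stat:weight} $G_0$ has at most $3n$ edges, $\omega(v)\ge d_{G_0}(v)$ for all $v$, and $\omega(V)\le7n$.
\item\label{stat:remote} The degrees in $G_0$ of the remote vertices sum to at most $7\delta n$.
\item\label{stat:value} Every pair $(H',T')$ at distance $m\le k/10$ from $(H_0,T_0)$ has value at most $\val(H_0)$.
\item\label{stat:cost} Suppose that such a pair has value $\val(H_0)$, and that $S'$ is a skeleton of $T'$ with $|S\triangle S'|\le k/2$. If $F$ is the set of vertices that are remote for $(T',S')$ but not for $(T_0,S)$, then
\[ |S|-|S'|\le1+10m+\gamma\,\omega(F). \]
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the last $N$ runs. Without rescaling, each of them multiplies the sum of $\lambda$ by at most $1+\delta$. If a vertex is remote at the end of $t$ of them, then $2^t\le n(1+\delta)^N$, and so $t\le3\delta N$. Hence at the end of some run, the degrees in $O$ of the remote vertices sum to at most $6\delta n$. Let $(H,T_0,S)$ be the triple at the end of that run, and $\lambda$ be the weights used in it.

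Obtain $H_0$ from $H$ by adding one missing edge at each leaf that has one. Call the added edges {\em extra}. No extra edge joins two leaves of $H$, because adding it alone would increase the value. So $H_0$ is normal and $\val(H_0)=\val(H)$. With $\omega(v)=\lambda(v)+d_{G_0}(v)$, Statements~\ref{stat:weight} and~\ref{stat:remote} hold.

Given $(H',T')$, mark the edges of $T'$. Also mark two edges of $H'$ (or the only one) at each end of each edge in $E(H_0)\triangle E(H')$. Obtain $H''$ from $H'$ by deleting the unmarked extra edges. A vertex that thereby becomes a leaf still has all its edges of $H$, and so is a leaf of $H$. Thus each deleted edge accounts for at most one new leaf, and $\val(H'')\ge\val(H')$. Moreover, $(H'',T')$ is at distance at most $5m$ from $(H,T_0)$, so the degrees in $H$ and $H''$ differ by at most $10m$ in total. Statements~\ref{stat:value} and~\ref{stat:cost} follow because neither Step~\ref{step:up} nor Step~\ref{step:side} applies to $(H,T_0,S)$.
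\end{proof}

\section{Operations Guided by an Optimal Tree}\label{sec:ops}
In this section and the next, $(H,T)$ is any normal pair with $\val(H)<\opt$. In particular, $H$ has a branch vertex. The operations below are used only in the analysis. They add only edges of $O$, and they keep $H$ normal.

The edges of $H$ split into {\em threads}. A thread is a path whose interior vertices have degree~2 in $H$ and whose ends are leaves or branch vertices; the two ends may coincide. A foreign edge is {\em loose} if at least one of its ends is a branch vertex, and is {\em double} if both are. A thread is {\em loose} if it contains a loose edge, which is necessarily its first or last edge.

Let $\nu$ be the number of double edges, and $\rho$ be the maximum number of loose edges whose simultaneous deletion leaves $H$ connected.

\begin{lemma}\label{lem:inT}
All but at most $\rho$ loose threads are contained in $T$.
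\end{lemma}
\begin{proof}
A thread not contained in $T$ has exactly one edge outside $T$. We can change $T$ within each such loose thread so that this edge is a loose one.
\end{proof}

A {\em slider} is a vertex $x$ with $d_H(x)=d_O(x)=2$ whose edges in $H$ are a foreign edge and an edge $xw\in E(O)$ to a branch vertex $w$. We say that $x$ is a slider {\em at} $w$, and call its other neighbor in $O$ its {\em target}. A slider is {\em lone} if both of its neighbors in $H$ are branch vertices.

None of the next three operations decreases the value, provided that $H$ remains connected.
\begin{description}
\item[Operation 1.] Delete a loose edge that has an end $x$ of degree~2, and add a missing edge at $x$ if there is one.
\item[Operation 2.] Delete a double edge, and add at most one missing edge.
\item[Operation 3.] For a slider $x$ at $w$ with target $y$, replace $xw$ by $xy$. We call this {\em sliding} $x$.
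\end{description}

We also need operations that can keep $T$ connected whatever the rest of $T$ looks like. A {\em gadget} consists of at most three loose threads, a {\em core} $Q$ of at most six vertices that induces a connected subgraph of their union, and a list of missing edges. Each listed edge has an end in $Q$, and the listed edges have at most two ends outside $Q$ in total. We require that the following be possible for every spanning tree $T^*$ of $G$ that contains the threads and has no other edge at their interior vertices.
\begin{description}
\item[Operation 4.] Replace some edges of the threads, all incident to $Q$, by equally many listed edges, so that $T^*$ remains a tree and no new leaf arises in $H$.
\end{description}
The gadget is {\em productive} if the replacement always deletes a foreign edge.

For example, the thread of a lone slider $x$ with target $y$ is a gadget with core $\{x\}$. We add $xy$ and delete the other edge at $x$ on the resulting cycle. This either slides $x$ or deletes a foreign edge.

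In the rest of this section, $w_1v_1\cdots v_mw_2$ is a thread with $m\ge1$ such that $w_1v_1$ is loose and $Q=\{v_1,\ldots,v_m\}\subseteq I$. A {\em route} is a Hamiltonian path of $(H\cup O)[Q]$. A vertex of $Q$ is {\em open} if it has an $O$-neighbor outside $Q$. The next proof uses the rotations of P\'osa \cite{Pos76}.

\begin{lemma}\label{lem:posa}
Suppose that $2\le m\le4$, or that $m=5$ and $v_m$ has at most one $O$-neighbor in $Q$. Then some route joins $v_m$ to an open vertex.
\end{lemma}
\begin{proof}
Let $Z$ be the set of vertices joined to $v_m$ by routes, and assume that none is open. Then each vertex of $Z$ has at least two $O$-neighbors in $Q$. If $v_1v_j\in E(O)$ with $j\ge3$, then $v_{j-1}\cdots v_1v_j\cdots v_m$ is a route, and so $v_{j-1}\in Z$.

We claim that two vertices of $Z$ are nonadjacent in $O$. Otherwise $|Z|\le2$, so $j$ is unique and the $O$-neighbors of $v_1$ are $v_2$ and $v_j$. Since $v_{j-1}$ is one of them, $j=3$. The same reasoning for the route $v_2v_1v_3\cdots v_m$ gives $v_2v_3\in E(O)$. Thus $O$ contains a triangle, which is impossible.

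A forest with at most five vertices and two nonadjacent vertices of degree at least~2 is a path on five vertices. So $m=5$, and $O[Q]$ is a route with $v_m$ as one end. Its other end is open, a contradiction.
\end{proof}

\begin{lemma}\label{lem:thread}
The thread is a productive gadget with core $Q$ in each of the following cases.
\begin{enumerate}
\item\label{stat:leaf} $w_2$ is a leaf and $m\le4$.
\item\label{stat:three} $v_mw_2$ is loose, $m\ge2$, and for some open vertices $\alpha$ and $\beta$, there are routes from $\alpha$ to $v_m$, from $v_1$ to $\beta$, and from $\alpha$ to $\beta$.
\item\label{stat:short} $v_mw_2$ is loose, and either $m\le4$, or $m=5$ and one of $v_1,v_5$ has at most one $O$-neighbor in $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $m=1$, then $v_1$ has a missing edge. We add it and delete the loose edge at $v_1$ on the resulting cycle. So, let $m\ge2$.

{\em Statement~\ref{stat:leaf}:} Lemma~\ref{lem:posa} gives a route from an open vertex $\alpha$ to $v_m$. Let $z\notin Q$ be an $O$-neighbor of $\alpha$. By normality, $z\ne w_2$. Replace the thread by the path $z\alpha\cdots v_mw_2$.

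{\em Statement~\ref{stat:three}:} Let $z,z'\notin Q$ be $O$-neighbors of $\alpha,\beta$, respectively. The forest $T^*-Q$ has two components, containing $w_1$ and $w_2$. If $z$ is in that of $w_1$, replace the thread by $z\alpha\cdots v_mw_2$. If $z'$ is in that of $w_2$, replace it by $w_1v_1\cdots\beta z'$. Otherwise $z$ and $z'$ are in different components, and we use $z\alpha\cdots\beta z'$.

{\em Statement~\ref{stat:short}:} If $m=5$, or if $v_1$ or $v_m$ is open, then by symmetry we may assume that $v_m$ is open and that Lemma~\ref{lem:posa} applies. Use Statement~\ref{stat:three} with $\beta=v_m$. Otherwise $m=4$, and $O[Q]$ is a path with interior vertices $v_1$ and $v_4$. Use $\alpha=v_3$ and $\beta=v_2$, with the routes $v_3v_2v_1v_4$, $v_1v_4v_3v_2$, and $O[Q]$.
\end{proof}

Sliding a vertex whose target lies on the thread usually cuts off a shorter thread with two loose ends. This fails if the slide reduces the degree of $w_1$ to~2, as in the following situation, where $v_0=w_1$.
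\begin{itemize}
\item[C1.] $d_H(w_1)=3$, a lone slider $x$ at $w_1$ has target $y=v_{i+1}\in Q$, and $v_iy$ is foreign.
\end{itemize}

\begin{lemma}\label{lem:self}
Suppose that Condition~C1 holds. The thread and the thread of $x$ yield a productive gadget in each of the following cases.
\begin{enumerate}
\item\label{stat:near} $i\le1$.
\item\label{stat:five} $m=5$, $v_5w_2$ is loose, all vertices of $Q$ have degree~2 in $O$, $i\in\{2,3\}$, and $yv_{i+2}\in E(O)$; except when $i=2$ and $v_2v_1v_5v_4v_3$ is a path in $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\em Statement~\ref{stat:near}:} The core is $\{x,w_1,v_1\}$. If $i=0$, replace $w_1y$ by $xy$. If $i=1$, take a missing edge $v_1z$. If $z$ is in the component of $T^*-v_1$ containing $w_1$, replace $v_1w_1$ by $v_1z$. Otherwise, replace $v_1y$ and $xw_1$ by $v_1z$ and $xy$.

{\em Statement~\ref{stat:five}:} The core is $Q$. By Lemma~\ref{lem:thread}, we may assume that $v_1$ and $v_5$ have both $O$-neighbors in $Q$. If a route joins $v_5$ to $y$, we replace the thread by $xy\cdots v_5w_2$. So, assume that there is no such route. The $O$-neighbors of $y$ are $x$ and $v_{i+2}$.

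{\em Case 1:} $y=v_4$. Then $v_1v_5\notin E(O)$, since $v_5v_1v_2v_3v_4$ is not a route. So $v_1v_2,v_1v_3\in E(O)$. Next, $v_2v_5\notin E(O)$, since $v_5v_2v_1v_3v_4$ is not a route. So $O[Q]$ is the path $v_2v_1v_3v_5v_4$. Statement~\ref{stat:three} in Lemma~\ref{lem:thread} applies with $\alpha=v_2$, $\beta=v_4$, and the routes $v_2v_1v_3v_4v_5$, $v_1v_2v_3v_5v_4$, and $O[Q]$.

{\em Case 2:} $y=v_3$. Then $v_1v_4\notin E(O)$, since $v_5v_4v_1v_2v_3$ is not a route. So $v_1v_2,v_1v_5\in E(O)$. As $O$ has no triangle, $v_5v_4\in E(O)$. This is the excluded case.
\end{proof}

\section{Finding Many Operations}\label{sec:count}
Root $O$ at an internal vertex. In this section, the words parent, child, and depth refer to $O$. Let $q=\lceil7/\epsilon\rceil$, and fix a residue $i_0$ such that at most $n/q$ vertices have depth congruent to $i_0$ modulo $q$.

Let $J$ be the set of leaves of $O$ that are not leaves of $H$. The following vertices are {\em special}: those in $J$, the root, those of depth congruent to $i_0$, and one interior vertex (if there is any) of each loose thread not contained in $T$. A vertex is {\em plain} if it is not special and has degree~2 in both $H$ and $O$.

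A {\em block} is a component of the graph obtained from $H$ by deleting all loose edges. In each block $B$, choose a spanning tree containing all edges of $B$ that are in $O$. The other $\mu(B)$ edges of $B$ are foreign and lie on distinct threads, none of which is loose. We call these threads {\em cyclic}. A thread that is neither loose nor cyclic is {\em firm}. Any two branch vertices in the same block are connected by firm threads.

A plain slider is {\em active} if it is lone or lies on a cyclic thread. An active slider at $w$ is {\em high} if it is the parent of $w$, and is {\em low} otherwise.

\subsection{Credits and Demands}
For a branch vertex $v$, let $\sigma(v)$ be the number of missing edges at $v$. For any other vertex, let $\sigma(v)=\max\{0,d_O(v)-2\}$. Each vertex $v$ gets a {\em credit} of $3\sigma(v)$, plus~1 if $v\in I$, plus~7 if $v$ is special. Each block has a {\em demand} of~1. Each thread has a demand of~2 for each of its loose edges that is not double, and a cyclic thread has a demand of~4.

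Let $\Delta=\opt-\val(H)$.

\begin{lemma}\label{lem:identity}
$10\Delta-\opt\le12\rho+5\nu+7(n/q+1)+(\mbox{total demand})-(\mbox{total credit})$.
\end{lemma}
\begin{proof}
Let $\mu=\mu(H)$. Let $b$, $c$, and $s$ be the numbers of blocks, cyclic threads, and loose edges that are not double. By normality, $\Delta=\mu-|J|$. Counting edges gives $s+\nu=b-1+\rho$ and $\mu=\rho+c$. Moreover,
\[ 2\mu=\sum_v\bigl(d_H(v)-d_O(v)\bigr)\le s+2\nu+|J|-\sum_v\sigma(v). \]
Writing $10\mu=4\mu+3\cdot2\mu$, we obtain
\begin{align*}
10\Delta-\opt&\le4\rho+4c+3s+6\nu-\Bigl(|I|+7|J|+3\sum_v\sigma(v)\Bigr)\\
&\le5\rho+5\nu+(b+2s+4c)-\Bigl(|I|+7|J|+3\sum_v\sigma(v)\Bigr).
\end{align*}
By Lemma~\ref{lem:inT}, at most $n/q+1+\rho$ special vertices lie outside $J$. The lemma follows.
\end{proof}

We now dispose of the demands of the blocks by the following rules.
\begin{description}
\item[Rule 1.] If there is a high slider at a branch vertex $w$, then $w$ gives it one credit.
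\item[Rule 2.] A block without branch vertices lies on a single thread, and passes its demand to that thread. ({\em Comment:} The thread then demands~5 if both its ends are loose, and~3 if one end is a leaf.)
\item[Rule 3.] If a block has a branch vertex $w$ that is special, has $\sigma(w)>0$, or gives nothing in Rule~1, then one such vertex pays the demand of the block.
\item[Rule 4.] In each remaining block, choose one branch vertex $w$. Its parent $x$ is a high slider, whose target $y$ is the parent of $x$. We call $w$ {\em wrapped} if $d_H(w)=3$ and there is a thread $wv_1\cdots v_5w_2$ with both ends loose and plain interior vertices, such that $y=v_3$ and $v_2v_1v_5v_4v_3$ is a path in $O$. If $w$ is wrapped, the block passes its demand to the {\em leg} of $w$, which is the thread starting with the edge from $w$ to its unique child. Otherwise, $y$ pays the demand of the block.
\end{description}

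A plain vertex $y$ that pays in Rule~4 is {\em taxed}, and we call $x$ {\em its slider}. The edge from a taxed vertex to its child is missing. Hence a taxed vertex has a foreign edge, an edge of $H$ between two taxed vertices is foreign, and a high slider is never taxed. The sliders of distinct taxed vertices lie in distinct blocks.

In Rule~4, a vertex pays at most once for each missing edge to a child. So no credit becomes negative. A vertex of degree~2 in $H$ is left with at least~1 unless it is taxed, with at least~2 if it is a high slider or is not plain, and with at least~6 if it is special.

A leg is not cyclic, because the other two threads at $w$ are loose. It therefore demands~1 or~3. We call a thread {\em unpaid} if its demand exceeds the remaining credit of its interior vertices. Since all demands are at most~5, the number $u$ of unpaid threads satisfies
\begin{equation}\label{eq:count}
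10\Delta-\opt\le12\rho+5\nu+5u+7(n/q+1).
\end{equation}

\subsection{Plans for Unpaid Threads}
A {\em plan} involves at most four threads of $H$. A plan of type P0 slides a low slider. Every other plan slides at most two of the sliders chosen in Rule~4, after which the involved threads and the added edges contain one of the following.
\begin{itemize}
\item[P1.] The threads of a productive gadget.
\item[P2.] A double edge.
\item[P3.] A loose edge $e$, not on a firm thread, that lies on a cycle formed by the involved threads, the added edges, and firm threads. (Firm threads are always those of the graph before the slides.)
\end{itemize}

If a plan has two slides, we order them so that the first one is not at an end of the thread of the second slider. This is possible. Indeed, the sliders lie in distinct blocks, so otherwise both would be lone and their threads would form a cycle, whereas the thread of an active lone slider is contained in $T$.

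\begin{lemma}\label{lem:plan}
Every unpaid thread has a plan. Each thread is involved in at most four of these plans.
\end{lemma}
\begin{proof}
Let $\Theta=w_1v_1\cdots v_mw_2$ be unpaid, written from left to right. It has no special interior vertex, and has at most four untaxed ones. In particular, its interior lies in $I$. If $\Theta$ contains a low slider, we have a plan of type P0. So, assume that it does not.

{\em Case 1:} $\Theta$ is cyclic. Suppose first that a taxed vertex $y$ of $\Theta$ has its slider outside $\Theta$. After that slide, a foreign edge at $y$ is as in P3.

Suppose next that $\Theta$ has a taxed vertex $y$, but none of the above kind. Then $y$ is unique, and we may assume that its slider is $v_1$. If the left edge of $y$ is foreign, it is as in P3 after the slide, because it lies on the cycle $v_1\cdots yv_1$. Otherwise, both neighbors of $y$ are untaxed interior vertices other than $v_1$. Then the credit is at least $2+1+1$, a contradiction.

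Suppose finally that no vertex of $\Theta$ is taxed. Since $\Theta$ has a foreign edge and no loose edge, $m\ge2$. If $m=3$, then $v_1$ or $v_3$ has a foreign edge, and if $m=2$, then both $v_1$ and $v_2$ do. Such a vertex is a high slider or is not plain. So the credit is at least~4 for every $m$, a contradiction.

\medskip
From now on, $\Theta$ is not cyclic. The slider of a taxed vertex of $\Theta$ therefore lies outside $\Theta$. If $\Theta$ is loose, it is contained in $T$, and so $w_1\ne w_2$. We may assume the following two facts.

\smallskip\noindent{\em Fact A: No two taxed vertices of $\Theta$ are adjacent.}
Otherwise, sliding their sliders creates a double edge.

\smallskip\noindent{\em Fact B: Suppose that $w_1v_1$ is loose and that some taxed vertex has a foreign left edge. Let $y=v_{i+1}$ be the first such vertex. Then $v_1,\ldots,v_i$ are untaxed, $i\ge2$, and the slider $x$ of $y$ satisfies Condition~C1.}

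To see this, suppose that there is a taxed vertex before $y$. The last one has a foreign right edge. Sliding its slider and $x$ creates a thread with two loose ends and at most four interior vertices, and Lemma~\ref{lem:thread} gives P1. So $v_1,\ldots,v_i$ are untaxed and $i\le4$. If $w_1$ remains a branch vertex when $x$ is slid, we obtain P2 for $i=0$ and P1 for $i>0$. So $x$ is a slider at $w_1$, and $d_H(w_1)=3$. If $x$ lies on a cyclic thread, then $v_iy$ is as in P3 after the slide. So $x$ is lone, and C1 holds. Finally, if $i\le1$, then Lemma~\ref{lem:self} gives P1 with no slide.

\medskip
{\em Case 2:} $w_1v_1$ is loose and $w_2$ is a leaf. At most two interior vertices are untaxed, and $v_m$ is one of them. By Fact~A, $m\le4$. So Lemma~\ref{lem:thread} gives P1.

{\em Case 3:} Both ends of $\Theta$ are loose. By Lemma~\ref{lem:thread}, we may assume that $m\ge5$. Then there is a taxed vertex, and by symmetry there is one with a foreign left edge. Let $y=v_{i+1}$ be as in Fact~B.

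Suppose that some taxed vertex has a foreign right edge. Fact~B, applied from the right, gives a taxed vertex $y'$ that is followed by at least two untaxed vertices and whose slider is at $w_2$. Then $y'\ne y$, and all vertices from $y$ to $y'$ are taxed. This contradicts Fact~A.

So every taxed vertex has its right edge in $O$, has a foreign left edge, and is followed by an untaxed interior vertex. This leaves two possibilities. In the first, $m=6$ and the taxed vertices are $v_3$ and $v_5$. We slide the slider of $v_5$, which is not at $w_1$, and apply Lemma~\ref{lem:thread} to the thread with interior $v_1,\ldots,v_4$. In the second, $m=5$, $y$ is the only taxed vertex, and $i\in\{2,3\}$. All five vertices are plain, since their credit is at most~4. Also $w_1$ is not wrapped, since $y$ is taxed. So Statement~\ref{stat:five} in Lemma~\ref{lem:self} gives P1.

{\em Case 4:} $w_1v_1$ is the only loose edge of $\Theta$, $w_2$ is a branch vertex, and $\Theta$ is not a leg. At most one interior vertex is untaxed. By Fact~B, a taxed vertex would have its left edge in $O$ and a foreign right edge. By Fact~A, it would then have two untaxed interior neighbors. So $m=1$, and $v_1$ has credit~1. Thus $v_1$ is a low slider, a contradiction.

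{\em Case 5:} $\Theta$ is the leg of a wrapped vertex $w$. We now write $\Theta=wu_1\cdots u_mw'$, and use $x,y,v_1,\ldots,v_5$ as in Rule~4. The plan slides $x$. This creates the thread
\[ \Theta'=y\,v_2\,v_1\,w\,u_1\cdots u_m\,w', \]
whose first edge is loose. Recall that $O$ contains the path $v_2v_1v_5v_4yxw$, followed by the first edge of $\Theta$, and that $d_O(w)=2$.

If $\Theta$ is not loose, then all its interior vertices are taxed and both its end edges are in $O$. Fact~A then forces $m=0$. The parent of $w'$ is the branch vertex $w$, so $w'$ cannot be a branch vertex, or else Rule~3 would have applied. Thus $w'$ is a leaf, and Lemma~\ref{lem:thread} applies to $\Theta'$.

So, assume that $u_mw'$ is loose. At most two of $u_1,\ldots,u_m$ are untaxed.

{\em Case 5.1:} None is taxed. Then $m\le2$. If $m=2$, the only possible $O$-neighbors of $u_2$ in the interior of $\Theta'$ are $u_1$ and $v_2$, and it cannot have both because $O$ is acyclic. So Statement~\ref{stat:short} in Lemma~\ref{lem:thread} applies to $\Theta'$.

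{\em Case 5.2:} Some are taxed, and each taxed one has its edge towards $w'$ in $O$. Each then has two untaxed interior neighbors, so $m=3$ and $u_2$ is taxed. We slide its slider as well, and apply Lemma~\ref{lem:thread} to the thread with interior $v_2,v_1,w,u_1$.

{\em Case 5.3:} Some taxed vertex has a foreign edge towards $w'$. By Fact~B (applied from $w'$) and Fact~A, $m=3$ and $u_1$ is the target of a lone slider $x'$ at $w'$. The $O$-neighbors of $u_1$ are $w$ and $x'$. If $v_2u_3\in E(O)$, replace $\Theta'$ by the path
\[ x\,w\,v_1\,v_2\,u_3\,u_2\,u_1\,x'. \]
After the slide, $x$ is adjacent to $y$ and $x'$ is adjacent to $w'$. So $\Theta'$ and the threads of $x$ and $x'$ form a productive gadget. If $v_2u_3\notin E(O)$, then $u_3$ is open in $\Theta'$, and we use Statement~\ref{stat:three} in Lemma~\ref{lem:thread} with $\beta=u_3$. If $v_2$ is open, take $\alpha=v_2$. Otherwise $v_2u_2\in E(O)$, and we take $\alpha=u_1$ with the route $u_1wv_1v_2u_2u_3$.

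\medskip
These cases cover all threads with positive demand. A thread is involved at most once as the unpaid thread, at most once as the thread of a slider chosen in Rule~4, and at most twice as the five-vertex thread of a wrapped vertex.
\end{proof}

We also regard a single Operation~1 or~2 as a plan involving one thread; the optional edge of Operation~2 is ignored here. Call a vertex {\em small} if its degree in $H$ is less than~32. A family of plans is {\em independent} if the following hold.
\begin{itemize}
\item No thread is involved in two plans.
\item Every vertex that is not small has two edges on no involved thread.
\item No small vertex on a thread of one plan lies on a thread of another plan, or is an end of an edge that another plan (including its gadget) may add.
\end{itemize}

\begin{lemma}\label{lem:thin}
A family of plans in which each thread is involved at most four times has an independent subfamily containing an absolute constant fraction of the plans.
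\end{lemma}
\begin{proof}
Reserve two random edges at each vertex that is not small, and drop the plans whose threads contain a reserved edge. The threads of a plan have at most eight ends, so it is dropped with probability at most $8\cdot\frac2{32}$. Fix a choice that keeps half of the plans. Draw an arc from a plan to each plan that shares a thread or a small vertex of a thread with it, or whose threads contain a small end of an edge that it may add. The out-degrees are bounded by an absolute constant. So the underlying graph has an independent set of linear size.
\end{proof}

\section{Performing Many Operations at Once}\label{sec:rounds}
A {\em batch} for a normal pair $(H,T)$ is a family of operations of one of three kinds.
\begin{itemize}
\item[B1.] Operations~1 or~3, such that $H-D$ is connected, where $D$ is the set of edges they delete.
\item[B2.] Operations~2, whose optional edges are left to our choice.
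\item[B3.] Operations~4, for gadgets whose threads are contained in $T$.
\end{itemize}
The operations must not interfere with one another. That is, they delete and add distinct edges, and performing any of them creates no leaf except the one that an Operation~1 may create by itself. In B3, moreover, the cores are disjoint, the threads are edge-disjoint, and no edge listed by one gadget ends in the interior of a thread of another. Operations taken from distinct plans of an independent family do not interfere, even after some slides of the family have been made.

The goal of this section is the next lemma.

\begin{lemma}\label{lem:rounds}
For every $\eta>0$ and every positive integer $R$, we can choose $\delta$, $M(\cdot)$, and $k(\cdot)$ so that the following can be done for $R$ rounds, starting from the pair $(H_0,T_0)$ of Lemma~\ref{lem:stable}. Given any batch of at least $\eta n$ operations for the current pair, we perform at least $\frac1{16}$ of them, and obtain a normal pair whose value is again exactly $\val(H_0)$.
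\end{lemma}

Let $h=\lceil48/\eta\rceil$ and $L=Rh$. Let $\delta$ be a sufficiently small constant multiple of $\eta/L$. Given $a$, we choose integers
\[ (a+1)/\delta\le\ell_0\ll\ell_1\ll\cdots\ll\ell_L\ll M\ll k \]
in this order, with each $\ell_j$ dividing the next. A quantity is {\em $j$-bounded} if it is bounded by a function of $\eta,R,a,\ell_0,\ldots,\ell_j$. Since there are only $R$ rounds, only finitely many such functions occur below. We take $\ell_{j+1}$ large compared with all $j$-bounded quantities, and $M$ large compared with all $L$-bounded ones.

\subsection{Cutting the Tree into Cells}
Root $T_0$ at $r$. The {\em mass} of a vertex is the $\omega$-weight of its subtree. Let $P$ be the set of vertices of $S$ with mass greater than $M$. It induces a subtree containing $r$, with at most $7n/M$ childless vertices. Split $P$ into at most $14n/M$ downward paths, in each of which every vertex but the last has exactly one child in $P$. Number the vertices of each path $0,1,2,\ldots$ from the top.

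A {\em $j$-segment} is a subpath from position $i\ell_j$ to position $(i+1)\ell_j$. Its {\em body} is the component of $T_0$ minus its two ends that contains its interior. We define {\em $j$-links} for $j=L,\ldots,0$. The body of a $j$-segment is a $j$-link if its weight is at most $\ell_j/\delta$ and, when $j<L$, the segment lies in a $(j+1)$-link at distance more than $\delta\ell_{j+1}$ from both neighbors of that link.

Let $Y_j$ be the set of vertices that have mass greater than $\ell_j$ and lie in no $j$-link. Then $Y_0\supseteq\cdots\supseteq Y_L\ni r$. The {\em $j$-cells} of a spanning tree $T$ are the components of $T-Y_j$. Each $j$-cell of $T_0$ is either a $j$-link, which has two neighbors, or a subtree of weight at most $\ell_j$, which has one. In particular, vertices outside $Y_j$ have $j$-bounded degree in $G_0$.

\begin{lemma}\label{lem:Y}
$|Y_0|\le CL\delta n$ for an absolute constant $C$.
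\end{lemma}
\begin{proof}
Consider first $P$. At most $14n\ell_L/M$ of its vertices lie in no $L$-segment. At each level $j$, the bodies are disjoint, so at most $7\delta n/\ell_j$ of them are too heavy. The distance condition excludes at most $2(\delta\ell_{j+1}+\ell_j)$ vertices of $P$ from each $(j+1)$-link. At most $2n/\ell_0$ vertices are ends of $0$-segments. So $|Y_0\cap P|$ obeys a bound of the stated form.

Consider next the vertices outside $S$. At most $7\delta n$ are remote. Vertices at the same positive distance from $S$ have disjoint subtrees, so at most $7an/\ell_0$ of the others have mass greater than $\ell_0$.

Finally, each vertex of $Y_0\cap(S\setminus P)$ lies in a maximal rooted subtree $U$ with $\ell_0<\omega(U)\le M$. The set $S\setminus U$ is a skeleton of $T_0$. So Statement~\ref{stat:cost} in Lemma~\ref{lem:stable} gives $|S\cap U|\le1+\gamma\omega(U)$. The sum over all such $U$ is at most $7n/\ell_0+7\gamma n$.
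\end{proof}

We {\em protect} two edges of $H_0$ at each vertex of $Y_0$. If the vertex is a leaf of $H_0$, we protect its only edge; by normality, it has no other edge in $G_0$.

If every $j$-cell of $T$ has at most two neighbors, the {\em $j$-frame} of $T$ is the tree on $Y_j$ obtained by deleting each cell with one neighbor and replacing each cell with two neighbors by an edge. A pair $(H,T)$ is {\em $j$-tame} if the following hold.
\begin{itemize}
\item[T1.] $H$ is a subgraph of $G_0$ containing all protected edges, $H[Y_j]=H_0[Y_j]$, and $T[Y_j]=T_0[Y_j]$.
\item[T2.] The $j$-cells of $T$ have $j$-bounded size and at most two neighbors each, and $T$ has the same $j$-frame as $T_0$.
\item[T3.] The ends of all edges in $E(T)\triangle E(T_0)$ are at $j$-bounded distance from $S$ in $T_0$.
\end{itemize}

We maintain a level $j$, initially~0, and the following invariant.
\begin{quote}
The current pair is $j$-tame. Moreover, there is a $j$-bounded $K$ such that every $W\subseteq V\setminus Y_j$ has a {\em witness}. This is a $j$-tame pair of value $\val(H_0)$, at distance at most $K|W|$ from $(H_0,T_0)$, which agrees with the current pair on all edges incident to $W$.
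\end{quote}
The invariant holds at the start. It also survives raising $j$ by one. Indeed, a $(j+1)$-cell of a $j$-tame pair is either a $j$-cell with one neighbor, or consists of a component of the $j$-frame minus $Y_{j+1}$ together with the adjacent $j$-cells. Such a component lies in a $(j+1)$-cell of $T_0$, and so has $(j+1)$-bounded weight. This gives T2, while T1 and T3 are immediate. To obtain a witness, replace each vertex of $W\cap Y_j$ by its neighbors in $G_0-Y_j$, and use T1.

\subsection{One Round}
Let $(H,T)$ be the current pair, and let a batch of at least $\eta n$ operations be given.

\paragraph{Choosing the level.} At level $i$, partition $V$ into the $i$-cells of $T$ and the singletons of $Y_i$. These partitions become coarser as $i$ grows. An edge of $G_0$ is {\em awkward} at level $i$ if its ends are separated at level $i$ but not at level $i+1$. Each edge is awkward at no more than one level. So among the $h$ levels starting with the current one, some level $j$ has at most $3n/h$ awkward edges. We move to that level. In all $R$ rounds, $j<L$. Below, cells are $j$-cells, and bounded means $j$-bounded.

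\paragraph{Assigning the operations to cells.} Discard the operations that may delete a protected edge. Assign each other operation to a cell $X$ of $T$ that contains its vertex $x$ (in B1), an end of its double edge (in B2), or its core (in B3). Discard it if there is no such cell.

At most $3|Y_0|$ operations are discarded. In B1, this holds because the vertices $x$ are distinct. In B3, it holds because the cores are disjoint and connected in $T$. In B2, an unprotected double edge inside $Y_j$ must lie in $T$. Otherwise, by T1, deleting it from $H_0$ would contradict Statement~\ref{stat:value} in Lemma~\ref{lem:stable}.

We next define the {\em items} of a cell $X$. Each item has a set of {\em new edges}, which may enter $T$. In B3, the items are the gadgets assigned to $X$, and their new edges are the listed ones. In B1 and B2, an assigned operation whose deleted edge is outside $T$ is an item without new edges. Let $D_X\subseteq E(T)$ consist of the edges deleted by the other operations assigned to $X$. Choose a set $A_X$ such that $T-D_X+A_X$ is a spanning tree, taking its edges from $H-D$ in B1 and from $O$ in B2. Each edge of $A_X$ incident to $X$ is an item, with itself as its new edge.

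Since $T-X$ has at most two components, at most one edge of $A_X$ is not incident to $X$, and such an edge exists only if $X$ has two neighbors. So passing from operations to items loses at most $|Y_0|$ in number.

For any set of items of $X$, we can perform equally many operations and obtain a pair. In B3, we perform the gadgets one after another. In B1 and B2, we add the selected edges of $A_X$ to $T-D_X$, and complete this forest to a tree with edges of $D_X$. We then perform the operations of the unused edges of $D_X$, and those of the selected items without new edges. In B2, the selected edges of $A_X$ not yet in $H$ serve as the optional edges.

We call the resulting change a {\em patch at $X$}. It changes only edges incident to $X$, adds only new edges to $T$, and does not decrease the value.

\paragraph{Selecting the patches.} Discard each item having a new edge that is awkward or has an end that is remote for $(T_0,S)$. An edge is new for at most two items. So the total loss so far is at most
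\[ 4|Y_0|+6n/h+14\delta n\le\eta n/2. \]
Now select each cell independently with probability $\frac12$. Keep an item if its cell is selected and none of its new edges ends in another selected cell. This has probability at least $\frac18$. Fix a selection that keeps at least $\frac18$ of the remaining items, and form the patch of the kept items at each selected cell. Together, the patches perform at least $\frac1{16}$ of the batch.

The next lemma shows that the patches can be applied independently of one another. It is the reason for the secondary objective in the algorithm.

\begin{lemma}\label{lem:patch}
Each of these patches preserves the value. If its cell $X$ has two neighbors $t_1$ and $t_2$, then after the patch, the tree still joins $t_1$ and $t_2$ by a path with interior in $X$.
\end{lemma}
\begin{proof}
Let $W$ be the union of $X$ and all cells containing a $G_0$-neighbor of $X$. Its size is bounded. Let $(H',T')$ be a witness for $W$. These cells are also cells of $T'$, with the same neighbors, and the frames of $T$ and $T'$ are equal. So $T-X$ and $T'-X$ partition the $G_0$-neighbors of $X$ in the same way. Hence applying the patch to $(H',T')$ gives a pair $(H'',T'')$.

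The patch changes the value of the witness exactly as it changes that of $(H,T)$. Indeed, vertices of $W$ have the same degrees in both, and no vertex of $Y_j$ can become or cease to be a leaf. The distance $m$ from $(H'',T'')$ to $(H_0,T_0)$ is bounded. So by Statement~\ref{stat:value} in Lemma~\ref{lem:stable}, the change is zero.

If the patch changes the tree, then $X$ contains an end of a new edge, and no end of a new edge is remote. Every vertex of $X$, and each of its neighbors in $T$, is joined to that end by a path of bounded length in $T$. By T3 for $T$, all these vertices are at bounded distance from $S$ in $T_0$. Therefore the patch preserves T3.

Assume for a contradiction that the second assertion fails. By T2, $t_1$ and $t_2$ are the neighbors of a $j$-link. So they lie in a $(j+1)$-link $U_0$, at distance more than $\delta\ell_{j+1}$ from its neighbors $s_1,s_2\in S$. Let $U$ be the $(j+1)$-cell of $T'$ containing $X$. Then $T'[U]-X$ has two components $U_1\ni t_1$ and $U_2\ni t_2$. With suitable numbering, the only edges of $T'$ leaving $U$ join $U_1$ to $s_1$ and $U_2$ to $s_2$.

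Since no new edge is awkward, each new edge leaving $X$ ends outside $U$. Hence $U_1$ and $U_2$ lie in different components $U_1^*$ and $U_2^*$ of $T''[U]$. Since $T''$ is acyclic, a new edge leaving $U_i^*$ must end in the component of $T'-X$ containing $t_{3-i}$. If both $U_1^*$ and $U_2^*$ had such an edge, $T''$ would contain a cycle. So we may assume that the edge to $s_1$ is the only edge of $T''$ leaving $U_1^*$.

We now shrink the skeleton. Let $S^+$ consist of $S$ and the paths in $T_0$ from $S$ to the ends of all edges in $E(T_0)\triangle E(T'')$. By T3, $|S^+\setminus S|$ is bounded. The forest $T''[S^+]$ has as many edges as the tree $T_0[S^+]$, and so is connected. Put $S'=S^+\setminus U_1^*$. Then $r\in S'$, and $T''[S']$ is connected.

A vertex outside $U_1^*$ is no farther from $S'$ in $T''$ than it is from $S$ in $T_0$, because its path to $S^+$ is unchanged and avoids $U_1^*$. All but boundedly many cells of $T_0$ are unchanged in $T'$. So for a bounded $K'$,
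\[ \omega(U)\le\ell_{j+1}/\delta+K' \qquad\mbox{and}\qquad |S|-|S'|\ge\delta\ell_{j+1}-K', \]
where the second inequality counts the vertices on the path from $t_1$ to $s_1$ in $T_0$. In particular, $|U|\le M$, and so $S'$ is a skeleton of $T''$. Statement~\ref{stat:cost} in Lemma~\ref{lem:stable}, with $\gamma=\delta^2/2$, now gives
\[ \delta\ell_{j+1}-K'\le1+10m+\delta\ell_{j+1}/2+K'. \]
This contradicts the choice of $\ell_{j+1}$.
\end{proof}

We can now finish the proof of Lemma~\ref{lem:rounds}. By Lemma~\ref{lem:patch}, a patch splits its cell $X$ into subtrees, each attached to the rest of the tree by exactly one edge. The only exception is that, if $X$ has two neighbors, one subtree is attached to exactly these two. Every point of attachment lies in $Y_j$ or in an unselected cell.

Consequently, applying any subfamily of the patches gives a spanning tree with the same frame. Cells remain bounded, because an unselected cell has boundedly many edges in $G_0$ and so receives boundedly many subtrees. Condition T1 is clearly preserved, and T3 was checked in the last proof. The patches change distinct edges and the operations do not interfere, so the value stays the same. We apply all the patches, and obtain a $j$-tame normal pair of value $\val(H_0)$.

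It remains to find a witness for a set $W$. The number of patches that change an edge incident to $W$ is at most a bounded multiple of $|W|$. Let $W'$ consist of $W$, the cells of these patches, and the $G_0$-neighbors of these cells outside $Y_j$. Apply just these patches to the old witness for $W'$. By the same reasoning, the result is $j$-tame and has value $\val(H_0)$. It agrees with the new pair on all edges incident to $W$. This restores the invariant and proves Lemma~\ref{lem:rounds}.

\section{Performance Analysis}\label{sec:analysis}
Assume for the moment that $\val(H_0)<(\frac9{10}-\epsilon)\opt$. Since $\opt\ge n/4$, every pair of this value has $10\Delta-\opt>\frac52\epsilon n$. By (\ref{eq:count}) and the choice of $q$, every normal pair of this value satisfies
\begin{equation}\label{eq:many}
12\rho+5\nu+5u\ge\epsilon n.
\end{equation}

\begin{lemma}\label{lem:phase}
There is an absolute constant $c\in(0,1)$ with the following property. From a normal pair satisfying (\ref{eq:many}), at most three rounds as in Lemma~\ref{lem:rounds}, each with a batch of size at least $c\epsilon n$, suffice to achieve one of the following.
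\begin{enumerate}
\item At least $c\epsilon n$ foreign edges are deleted.
\item At least $c\epsilon n$ operations are performed, and each performed operation slides a low slider or replaces one foreign edge by an edge of $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
All constants hidden in $\Omega(\cdot)$ below are absolute. Whenever $\rho+\nu=\Omega(\epsilon n)$, one more round achieves the first outcome. Indeed, there are then $\Omega(\epsilon n)$ double edges, or $\Omega(\epsilon n)$ other loose edges that can be deleted simultaneously. Lemma~\ref{lem:thin} turns them into a batch of kind B2 or B1.

So, by (\ref{eq:many}), we may assume that $u=\Omega(\epsilon n)$. By Lemmas~\ref{lem:plan} and~\ref{lem:thin}, there is an independent family of $\Omega(\epsilon n)$ plans. We may assume that they have the same type and the same sequence of lone and non-lone sliders. In each round, we take the next step of every plan whose earlier slides have all been made. There are $\Omega(\epsilon n)$ such plans each time, as we now explain.

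Slides on cyclic threads form a batch of kind B1, because the ends of each deleted edge remain connected through the rest of its thread and firm threads. Slides of lone sliders, and the final steps of plans of type P1, are gadgets. If at least half of these gadgets have a thread not contained in the current tree, then $\rho=\Omega(\epsilon n)$ by Lemma~\ref{lem:inT}, and we use this round to finish as above. Otherwise, the remaining gadgets form a batch of kind B3. If at least half of the performed gadgets delete foreign edges, we have the first outcome. Otherwise, $\Omega(\epsilon n)$ slides have been made.

Plans of type P0 thus give one of the two outcomes in one round, and plans of type P1 give the first outcome within three. For type P2, we have $\nu=\Omega(\epsilon n)$ after at most two rounds. For type P3, the cycle through the edge $e$ of one plan avoids the edges $e$ of all other plans. So these edges can be deleted simultaneously, and $\rho=\Omega(\epsilon n)$. In both cases, one more round finishes the proof.
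\end{proof}

\begin{theorem}\label{th:main}
For every fixed $\epsilon>0$, the algorithm (with suitable parameters) runs in polynomial time and achieves an approximation ratio of $\frac9{10}-\epsilon$ for MIST.
\end{theorem}
\begin{proof}
We may assume that $\epsilon<1$. Give an edge of $O$ whose lower end has depth $d$ the {\em price} $(i_0-d)\bmod q$. Give every other edge the price $A=\lceil2q/(c\epsilon)\rceil$. Let $\Phi(H)$ be the total price of the edges of $H$. Then $0\le\Phi(H_0)\le(q+2A)n$.

Each outcome of Lemma~\ref{lem:phase} decreases $\Phi$ by at least $c\epsilon n$. In the first, the deleted foreign edges have total price at least $2qn$, no foreign edge is added, and all of $O$ has price at most $qn$. In the second, every operation decreases $\Phi$ by at least~1. For a slide, this holds because a low slider is not special and exchanges the edge to its parent for the edge to its child.

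Choose the parameters by Lemma~\ref{lem:rounds}, with $\eta=c\epsilon$ and $R=3\lceil(q+2A)/(c\epsilon)\rceil+3$. Suppose that $\val(H_0)<(\frac9{10}-\epsilon)\opt$. The value does not change during $R$ rounds, so we can apply Lemma~\ref{lem:phase} $R/3$ times. This makes $\Phi$ negative, a contradiction. The theorem now follows from Lemmas~\ref{lem:tree} and~\ref{lem:time}.
\end{proof}

\begin{corollary}\label{cor:tsp}
For every fixed $\epsilon>0$, there are polynomial-time algorithms achieving a ratio of $\frac9{10}-\epsilon$ for maximum path cover and a ratio of $\frac{11}{10}+\epsilon$ for the $(1,2)$-TSP.
\end{corollary}
\begin{proof}
Let $p$ be the maximum number of edges in a path cover of a graph $F$. Add a vertex $z$ adjacent to all vertices of $F$, and a leaf adjacent to $z$. Joining one end of each path to $z$ gives a spanning tree with $p+1$ internal vertices. Conversely, as in \cite{CHW16}, root any spanning tree at $z$ and keep one edge to a child at each internal vertex other than $z$. This gives a path cover of $F$. So Theorem~\ref{th:main} yields a path cover with at least $(\frac9{10}-\epsilon)p-1$ edges. Exhaustive search over small edge sets handles the case $p\le1/\epsilon$, and rescaling $\epsilon$ gives the first assertion.

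For the second, let $F$ be the graph of the edges of length~1 on $n$ cities. An optimal tour has length $t\ge\max\{n,2n-p-1\}$. Our path cover extends to a tour of length at most $2n-(\frac9{10}-\epsilon)p\le(\frac{11}{10}+\epsilon)t+1$. Solving small instances exactly and rescaling $\epsilon$ completes the proof.
\end{proof}

Finally, we show that larger exchanges do not help. The next theorem is the analogue for MIST of Zhong's lower bound \cite{Zho19} for the $(1,2)$-TSP.

\begin{theorem}\label{th:tight}
For every $k$ and every $\epsilon>0$, there are arbitrarily large graphs $G$ with a spanning tree $T$ such that $\val(T)\le(\frac9{10}+\epsilon)\opt(G)$ and no change of at most $k$ edges turns $T$ into a connected spanning subgraph of larger value.
\end{theorem}
\begin{proof}
Take a cubic bipartite graph $\Gamma$ with $t$ vertices and large girth $g>2k+2$; such graphs exist by \cite{ES63} and a bipartite double cover. Split $\Gamma$ into a perfect matching and cycles, and orient the cycles. Replace each vertex $z$ by a 5-cycle $a_zb_zc_zd_ze_z$. For each arc $(z,z')$, add the {\em ring edge} $d_zc_{z'}$. For each matching edge $zz'$, add the {\em matching edge} $a_za_{z'}$, and join exactly one of $e_z,e_{z'}$, say $e_z$, to a common new vertex $r$. Let $T$ be the union of the paths
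\[ r\,e_zd_zc_zb_za_z\,a_{z'}b_{z'}c_{z'}d_{z'}e_{z'}. \]
Then $n=5t+1$ and $\val(T)=n-t/2$. The ring edges and the paths $c_zb_za_ze_zd_z$ form at most $t/g$ cycles. So $\opt\ge5t-2t/g$, which gives the claimed ratio.

Let $H$ be a connected spanning subgraph differing from $T$ in at most $k$ edges. Adding edges of the 5-cycles at leaves does not decrease the value, so we may assume that $H$ has no leaf. Let $F\subseteq E(\Gamma)$ correspond to the ring edges in $H$ and the matching edges not in $H$. Since $|F|\le k<g$, $F$ is a forest.

Let $f(z)$ be the sum of $d_H(v)-2$ over the five vertices of $z$, plus~1 if $re_z\in E(H)$. Then $\sum_zf(z)=2\mu(H)$, and $f(z)$ has the same parity as the number of ring and matching edges of $H$ at $z$.

If $f(z)=0$, then $H$ contains the path $c_zb_za_ze_zd_z$ and omits the matching edge at $z$. By connectivity, it contains both ring edges at $z$. So $z$ has degree~3 in $F$. If $z$ has degree~1 in $F$, then $f(z)$ is even and nonzero, and hence at least~2. A forest has at least as many vertices of degree~1 as of degree~3. Therefore $2\mu(H)\ge t$, and $\val(H)\le\val(T)$.
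\end{proof}

Started from this tree, our algorithm may simply remove the paths from $S$ one at a time. Once $S=\{r\}$, no change reduces the cost, and the algorithm returns $T$. So the constant $\frac9{10}$ in Theorem~\ref{th:main} is exact for the algorithm. Whether another method can exceed $\frac9{10}$ remains open, even for maximum path cover.

\end{document}
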